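# A flat moduli problem for ramified unitary local models

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a moduli description of the local models for ramified unitary groups, for every signature, every parahoric level and every odd residue characteristic. The one new condition is that the determinant of the Hodge filtration be a primitive form of the prescribed type. We deduce Pappas's conjecture on the flatness of the wedge model in full. We also disprove the Pappas–Rapoport spin conjecture in even dimension, and Smithling's strengthened spin conjecture.

## 1. Introduction

### 1.1. The moduli problems

Let $F/F_0$ be a ramified quadratic extension of $p$-adic fields, $p\ne2$. Choose a uniformizer $\pi$ of $F$ with $\bar\pi=-\pi$, and put $O=O_F$. Let $n=r+s\ge3$ with $s\le r$. Put $m=\lfloor n/2\rfloor$ and $l^*=n+1-l$.

Give $F^n$ the hermitian form $\phi(ae_l,be_{l'})=\bar ab\,\delta_{l',l^*}$, and the alternating and symmetric forms
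$$\langle x,y\rangle=\tfrac12\operatorname{tr}(\pi^{-1}\phi(x,y)),\qquad (x,y)=\tfrac12\operatorname{tr}\phi(x,y).$$
For $j=bn+c$ with $0\le c<n$, let
$$\Lambda_j=\sum_{l\le c}\pi^{-b-1}O e_l+\sum_{l>c}\pi^{-b}O e_l .$$
Write $\Pi=\pi\otimes1$.

For nonempty $I\subset\{0,\dots,m\}$, the *naive local model* $M_I^{\rm naive}$ [RZ, PR2] assigns to an $O$-algebra $R$ the families of $\Pi$-stable rank $n$ direct summands
$$\mathcal F_j\subset\Lambda_j\otimes_{O_{F_0}}R\qquad(j\in\pm I+n\mathbb Z)$$
with the following properties:

- they are compatible with the inclusions of lattices and the isomorphisms $\Pi:\Lambda_j\to\Lambda_{j-n}$;
- $\mathcal F_{-j}=\mathcal F_j^\perp$ for $\langle\,,\rangle$;
- (Kottwitz condition) $\det(T-\Pi\mid\mathcal F_j)=(T-\pi)^s(T+\pi)^r$.

The *local model* $M_I^{\rm loc}$ is the closure of the generic fibre. Call $I$ *parahoric* unless $n=2m$, $m-1\in I$ and $m\notin I$. These sets index the conjugacy classes of parahoric subgroups. The problem, which goes back to Pappas [P], is to describe the functor that $M_I^{\rm loc}$ represents.

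Let $V=F^n\otimes_{F_0}F=V_+\oplus V_-$, where $\Pi=\pm\pi$ on $V_\pm$. Put
$$W=\textstyle\bigwedge^nV,\qquad W^{r,s}=\bigwedge^rV_-\otimes\bigwedge^sV_+\subset W.$$
Under $SO(V)$, the space $W$ is a sum of two irreducible representations $W^+\oplus W^-$, labelled so that $\bigwedge^nV_-\subset W^+$. Put $\epsilon=(-1)^s$.

For a subspace $U\subset W$, let $U_j=U\cap\bigwedge^n_O(\Lambda_j\otimes O)$. This is a direct summand, and $\bar U_j$ denotes its reduction modulo $\pi$. We say that $\mathcal F_j$ *lies in* $U$ if $\bigwedge^n\mathcal F_j\subset U_j\otimes_OR$.

Three successive refinements of the naive problem have been proposed. Each is imposed for all $j$.

- The *wedge model* $M_I^\wedge$ [P]: if $r\neq s$, then $\bigwedge^{s+1}(\Pi+\pi)$ and $\bigwedge^{r+1}(\Pi-\pi)$ vanish on $\mathcal F_j$.
- The *spin model* $M_I^{\rm spin}$ [PR2]: in addition, $\mathcal F_j$ lies in $W^\epsilon$.
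- The *strengthened spin model* $M_I^{\rm ss}$ [S3]: in addition, $\mathcal F_j$ lies in $W^\epsilon\cap W^{r,s}$.

All three contain $M_I^{\rm loc}$.

### 1.2. Previous results

Pappas conjectured that $M^\wedge_{\{0\}}$ is flat, and proved it for $s=1$ [P]. The best result so far is due to Luo [L2], who proved it for $r>s$ and $p\ge2s-1$. Other approaches are announced in the introductions of [S3] and [L2]; to my knowledge they have not appeared.

Pappas and Rapoport conjectured that $M_I^{\rm spin}$ is flat [PR2, Conj. 7.3]. Smithling proved that it is topologically flat [S1, S2]. In [S3] he found a counterexample for odd $n$, noted that none was known for even $n$, and conjectured that $M_I^{\rm ss}$ is always flat. Luo [L1] proved Smithling's conjecture for $s=1$.

Lourenço, Richarz, Viehmann and Wedhorn [LRVW] recently described v-sheaf local models in great generality. Their result gives topological flatness and leaves the scheme structure open. For $s\ge2$ and $I\neq\{0\}$, no flat moduli description was known in general dimension.

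### 1.3. New results

Let $P=P^{r,s}$ be the space of *primitive* elements of $W^{r,s}$, that is, the kernel of the contraction $W^{r,s}\to\bigwedge^{n-2}V$ with $\langle\,,\rangle$. Define $M_I^{\rm prim}\subset M_I^{\rm naive}$ by the closed condition
$$\textstyle\bigwedge^n\mathcal F_i\subset P_i\otimes_OR\qquad\text{for all } i\in I.$$

**Theorem A.** *For every signature, every parahoric $I$ and every odd $p$, we have $M_I^{\rm prim}=M_I^{\rm loc}$.*

When $r=s$, the space $P$ is defined over $F_0$, so the description descends to the reflex field. The condition is invariant under automorphisms of the polarized lattice chain. It can therefore be imposed on the Hodge filtration in the moduli problems of [RZ] that have these local models. By the local model diagram, it cuts out the flat closure of the generic fibre there.

**Theorem B (Pappas's conjecture).** *For every signature and every odd $p$, the scheme $M_{\{0\}}^\wedge$ is flat. In particular, over a field of odd characteristic, the scheme of $n\times n$ matrices*
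$$X=X^t,\qquad X^2=0,\qquad\det(T-X)=T^n,\qquad\textstyle\bigwedge^{s+1}X=0$$
*is reduced.*

**Theorem C.** *Let $I$ be parahoric. If $s\ge2$, $r-s\ge4$ and $\max I\ge4$, then neither $M_I^{\rm spin}$ nor $M_I^{\rm ss}$ is flat.*

Thus both spin conjectures fail for signature $(6,2)$, even at Iwahori level.

### 1.4. Method

Following Görtz [G], we embed special fibres in affine flag varieties. By an argument of Ramanathan [R], unions of Schubert varieties are cut out by sections of any ample line bundle. Our main step, Theorem 4.2, is that every section of the determinant bundle is a linear form in the Plücker coordinates. A dimension count then shows that the linear equations of the special fibre lift to characteristic zero. For $SL_n$, linear equations in Plücker coordinates were studied by Muthiah, Weekes and Yacobi [MWY].

## 2. Preliminaries and quoted results

All statements may be checked after unramified base change. From now on $F_0$ is complete with algebraically closed residue field $k$.

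Let $M_I^{\rm loc}\subset M\subset M_I^{\rm naive}$ be closed subschemes. Then $M$ is flat if and only if $M=M_I^{\rm loc}$. For this it suffices that the special fibres agree. Indeed, flatness of $M_I^{\rm loc}$ then gives $J/\pi J=0$ for its ideal $J$ in $M$, and $J$ is killed by a power of $\pi$.

The spaces $V_\pm$ are dual Lagrangians. So $P$ is the traceless part of $\bigwedge^rV_+^*\otimes\bigwedge^sV_+$. It is an irreducible $GL(V_+)$-module, and
$$\dim P=\binom ns^2-\binom n{s-1}\binom n{s+1}.\tag{1}$$
The generic fibre of $M_I^{\rm naive}$ parametrizes the sums of an $s$-plane in $V_+$ and its annihilator in $V_-$. Their Plücker vectors lie in $P$, and they span $P$ by irreducibility. Hence $M_I^{\rm loc}\subset M_I^{\rm prim}$ and $P\subset W^\epsilon$.

### 2.1. Lattice chains

Let $K=k((u))$ with $\bar u=-u$. Define a hermitian form $h$ and lattices $\lambda_j$ in $K^n$ by the formulas for $\phi$ and $\Lambda_j$. Let $G=SU(h)$ over $k((u^2))$, with loop group $LG$.

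Let $G_I\subset LG$ be the stabilizer of the $\lambda_i$ with $i\in I$. It is a parahoric subgroup; put $Fl_I=LG/G_I$. For $I=\{0,\dots,m\}$ we write $B$ and $Fl$. A *Schubert variety* is a reduced $B$-orbit closure. A *Schubert union* is a reduced finite union of Schubert varieties.

Let $\mathcal X_I(R)$ be the set of chains $(L_j)_{j\in\pm I+n\mathbb Z}$ of $R[[u]]$-lattices in $R((u))^n$ such that:

- $L_{j-n}=uL_j$, and $L_{-j}$ is the $h$-dual of $L_j$;
- $L_{j'}/L_j$ is projective over $R$ of rank $j'-j$ for $j\le j'$;
- $\bigwedge^nL_j=\bigwedge^n\lambda_j\otimes R[[u]]$.

Étale locally such a chain is $g\lambda_\bullet$ with $g$ unitary ([RZ, Thm. 3.16], [PR1, §4]). The element $d=\det g$ lies in $R[[u]]^\times$ and has norm one. So locally $d=\pm a/\bar a$, where $a=(1\pm d)/2$ is a unit. Since $\operatorname{diag}(a,1,\dots,1,\bar a^{-1})$ fixes $\lambda_\bullet$, we may take $\det g=\pm1$.

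For odd $n$, the scalar $-1$ removes the sign. For even $n$, let $\tau$ interchange $e_m$ and $e_{m+1}$. It normalizes $B$ and fixes $\lambda_j$ for $j\not\equiv m \pmod n$. Thus
$$\mathcal X_I=Fl_I\sqcup\tau Fl_I\quad\text{if $n=2m$ and $m\in I$},\qquad \mathcal X_I=Fl_I\quad\text{otherwise}.$$
Everything we prove about $Fl_I$ transfers to $\tau Fl_I$ by translation. For $n=2m$ we also have $G_{\{m-1\}}=G_{\{m-1,m\}}$, because $G_{\{m-1\}}$ acts on the quadratic plane $\lambda_{m+1}/\lambda_{m-1}$ through $SO_2$.

Identify $\bar\Lambda_j=\Lambda_j\otimes k$ with $\lambda_j/u^2\lambda_j$. Setting $\mathcal F_j=uL_j/u^2\lambda_j$ gives
$$M^{\rm naive}_{I,k}=\{L_\bullet\in\mathcal X_I:\ u\lambda_j\subset L_j\subset u^{-1}\lambda_j\text{ for all }j\}.\tag{2}$$
This is the embedding of [PR2, §3.3], rescaled by $u^{-1}$. The Kottwitz condition is the determinant condition in $\mathcal X_I$. Indeed, if $\chi$ is the characteristic polynomial of $u$ on $L_j/u\lambda_j$, then $\bigwedge^n(u\lambda_j)=\chi(u)\bigwedge^nL_j$.

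### 2.2. Quoted results

**(F1)** [PR1, Thms. 0.2, 0.3 and §9]. The ind-scheme $Fl_I$ is the inductive limit of its Schubert varieties. These are normal, and they are the Kac–Moody Schubert varieties of type $A_{n-1}^{(2)}$.

In particular, every morphism from a scheme of finite type to $Fl_I$ factors through a Schubert variety. By normality, if a Schubert variety $S\subset Fl$ has image $\bar S\subset Fl_I$, then $\mathcal O_S$ pushes forward to $\mathcal O_{\bar S}$.

**(F2)** [Mat, Li]. A dominant weight defines a globally generated line bundle on each Schubert variety, which is ample if the weight is regular. The dual of its space of sections has the character of a Demazure submodule of the complex integrable module with that highest weight.

**(F3)** [PR2, Thm. 4.1] with Zhu's coherence theorem [Z]; see also [PZ]. For parahoric $I$, the special fibre $M^{\rm loc}_{I,k}$ is reduced. It is a Schubert union in one component of $\mathcal X_I$.

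**(F4)** [S1, S2]. For parahoric $I$, the schemes $M_I^{\rm spin}$ and $M_I^{\rm loc}$ have the same underlying space.

We also use the basic properties of Frobenius splitting [BK, §§1.1–1.2]. Unions and intersections of compatibly split subschemes are compatibly split, hence reduced. Splittings descend along maps $f$ with $f_*\mathcal O=\mathcal O$, compatibly with images. If $Y'$ is compatibly split in a projective scheme $Y$, then $H^1(Y,\mathcal I_{Y'}\otimes\mathcal L)=0$ for ample $\mathcal L$.

## 3. Consequences of Frobenius splitting

For Schubert unions $A,A'\subset Fl$, put
$$A\tilde\times A'=\{(gB,gx):gB\in A,\ x\in A'\}\subset Fl\times Fl.$$
This is a fibre bundle over $A$ with fibre $A'$. Let $e\in Fl$ be the base point.

**Lemma 3.1.** *Let $S,S'\subset Fl$ be Schubert varieties and $Y=S\tilde\times S'$.*

1. *$Y$ has a splitting compatible with $A\tilde\times A'$ for all Schubert unions $A\subset S$ and $A'\subset S'$.*
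2. *Let $Y'=S\tilde\times S''$ for a Schubert variety $S''\subset S'$. For every globally generated line bundle $\mathcal N$ on $Y$, the map $H^0(Y,\mathcal N)\to H^0(Y',\mathcal N)$ is surjective.*

*Proof.* Concatenating reduced words for $S$ and $S'$ gives a Bott–Samelson variety $Z$ and a birational morphism from $Z$ to the normal variety $Y$. Let $Z_a$ be the boundary divisors. Then
$$\omega_Z^{-1}=\mathcal O(\textstyle\sum Z_a)\otimes{\rm pr}_2^*\mathcal L_\rho,$$
where $\rho$ is the sum of the fundamental weights ([Mat], [BK, Prop. 2.2.2]).

Choose a section $\sigma$ of $\mathcal L_\rho$ on ${\rm pr}_2(Y)$ with $\sigma(e)\ne0$. By the Mehta–Ramanathan criterion [BK, 1.3.11 and 1.4.10], $Z$ is split compatibly with all $Z_a$ and with the zero set of ${\rm pr}_2^*\sigma$. This splitting descends to $Y$. Each $A\tilde\times A'$ is a union of images of intersections of the $Z_a$. This proves (1).

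Let $D_1\subset S$ be the zero divisor of a $B$-eigenvector in $H^0(S,\mathcal L_\rho)$. The divisor $D={\rm pr}_1^*D_1+{\rm pr}_2^*\operatorname{div}\sigma$ is ample, and its support is compatibly split. It does not contain the diagonal $S\tilde\times\{e\}$, so it does not contain $Y'$.

Let $p^a$ exceed the multiplicities of $D$. Since $Y$ is normal, the $a$-th iterate of the splitting maps ${\rm Fr}^a_*\mathcal O(D)$ to $\mathcal O$. Since $Y'$ is integral and not contained in $D$, it maps ${\rm Fr}^a_*\mathcal I_{Y'}(D)$ to $\mathcal I_{Y'}$. So $\mathcal I_{Y'}\otimes\mathcal N$ is a direct summand of ${\rm Fr}^a_*(\mathcal I_{Y'}\otimes\mathcal N^{p^a}(D))$. The latter has no $H^1$, because $\mathcal N^{p^a}(D)$ is ample. ∎

**Lemma 3.2.** *Let $S\subset Fl_I$ be a Schubert variety, $A\subset S$ a Schubert union, and $\mathcal L$ an ample line bundle on $Fl_I$.*

1. *Scheme-theoretic intersections of Schubert unions in $S$ are reduced, and $H^0(S,\mathcal L)\to H^0(A,\mathcal L)$ is surjective.*
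2. *$A$ is the scheme-theoretic zero locus of $H^0(S,\mathcal I_A\otimes\mathcal L)$.*
3. *Let $\kappa:Fl\to Fl_I$ be the projection. Let $\mathcal E=\kappa_*\mathcal N$ and $\mathcal E'=\kappa_*\mathcal N'$, where $\mathcal N,\mathcal N'$ are line bundles attached to dominant weights. Then the multiplication map*
$$H^0(S,\mathcal E)\otimes H^0(S,\mathcal E')\to H^0(S,\mathcal E\otimes\mathcal E')$$
*is surjective.*

*Proof.* Put $\tilde S=\kappa^{-1}S$. Let $S'\subset Fl$ be the closure of a $G_I$-double coset, so large that $\tilde S\times\tilde S\subset Y:=\tilde S\tilde\times S'$. Then $Y$ is the full preimage of its image $\bar Y\subset Fl_I\times Fl_I$.

The splitting of Lemma 3.1 descends to $\bar Y$. It is compatible with the diagonal $\Delta_S$ and, for every $A$, with $\Delta_A$ and $\bar Y_A={\rm pr}_1^{-1}(A)$. Restricting it to $\Delta_S$ gives (1).

For (2), let $f\in H^0(S,\mathcal I_A\otimes\mathcal L^{d+1})$ with $d\ge1$. Since $\Delta_S\cap\bar Y_A=\Delta_A$, there is a section of the ample bundle $\mathcal L\boxtimes\mathcal L^d$ on $\Delta_S\cup\bar Y_A$ which equals $f$ on $\Delta_S$ and $0$ on $\bar Y_A$. Extend it to $\bar Y$ and restrict to $S\times S$. This gives an element of $H^0(S,\mathcal I_A\otimes\mathcal L)\otimes H^0(S,\mathcal L^d)$ with product $f$. Taking $d$ large proves (2).

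For (3), apply Lemma 3.1(2) to $\mathcal N\boxtimes\mathcal N'$ and
$$Y'=\tilde S\tilde\times(G_I/B)=\tilde S\times_S\tilde S.$$
The sheaves $\mathcal E,\mathcal E'$ are vector bundles by Kempf vanishing, so the sections on $Y'$ are $H^0(S,\mathcal E\otimes\mathcal E')$. Restriction from $Y$ to $Y'$ factors through $\tilde S\times\tilde S$, where the sections are $H^0(S,\mathcal E)\otimes H^0(S,\mathcal E')$. ∎

## 4. Plücker coordinates give all sections

Let $\beta(x,y)$ be the coefficient of $u^{-2}$ in $h(x,y)$. This is a symmetric $k$-bilinear form, and $L_j^\perp=L_{n-j}$ for every chain.

Given a Schubert variety in $Fl$, choose a large multiple $N$ of $n$ such that $\lambda_{-N}\subset L_0$ on it. Then $E=\lambda_{n+N}/\lambda_{-N}$ is a nondegenerate quadratic space. For $0\le i\le m$, the bundle $\mathcal U_i=L_i/\lambda_{-N}$ is isotropic in $E$, and $\mathcal U_m$ is maximal isotropic. Put $\mathcal L_i=(\det\mathcal U_i)^{-1}$. It is ample on $Fl_{\{i\}}$, since $L_i$ determines the chain.

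We use standard facts on spinors [C]. Let $\mathbb S$ be a simple module over the Clifford algebra of $E$. For isotropic $U\subset E$, the subspace $\mathbb S^U$ killed by $U$ is a simple module for the Clifford algebra of $U^\perp/U$. For maximal isotropic $U$, it is the line of *pure spinors*. If a Lagrangian is the graph of a skew matrix, the coordinates of its pure spinor are the principal Pfaffians, up to nonzero constants.

Let $\mathcal P$ be the dual of the line bundle $\mathbb S^{\mathcal U_m}$. We call the elements of $\mathbb S^*$, viewed as sections of $\mathcal P$, *spinor coordinates*. Enlarging $N$ changes neither $\mathcal P$ nor the space of sections they give.

**Proposition 4.1.** *For every Schubert variety $X\subset Fl_{\{m\}}$, the map $\mathbb S^*\to H^0(X,\mathcal P)$ is surjective.*

*Proof.* We bound the space of all sections from above and the space of spinor coordinates from below. The lower bound uses the appearance of Schur $Q$-functions as spinor coordinates, familiar from the BKP hierarchy [Y].

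*Step 1: a graded model.* Let $\ell=n$ if $n$ is odd, and $\ell=n-1$ if $n$ is even. Let $z^\ell=u$ and $\bar z=-z$. Give the $K$-vector space $k((z))$ the hermitian form $u^{-2}[\bar x x']$, where $[\ ]$ retains the terms whose exponent is divisible by $\ell$. If $n$ is even, add an orthogonal line $Ky$ with $h(y,y)=-u^{-2}$. Then
$$\beta(z^a,z^b)=(-1)^a\delta_{a+b,0},\qquad\beta(y,y)=-1.$$

Set $\deg z=1$, $\deg u=\ell$ and $\deg y=0$. For odd $n$, the filtration by degree is a complete self-dual chain with $\lambda_m=zk[[z]]$. For even $n$, it becomes one after inserting the $u$-power multiples of
$$\lambda_m=zk[[z]]\oplus uk[[u]]y\oplus k(1+y).$$
All complete self-dual chains in $n$-dimensional hermitian spaces over $K$ are isometric. So we may identify this chain with $\lambda_\bullet$.

The grading defines a $\mathbb G_m$-action which normalizes $LG$ and $B$. Each simple affine root vector shifts degree by one, so this is the principal grading. Lift the action to $\mathbb S$ so that it fixes the pure spinor of $\lambda_m$. Each $H^0(S,\mathcal P)$ is then graded, and we choose the sign so that degrees are nonnegative.

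*Step 2: the upper bound.* The bundle $\mathcal P$ has degree one on the Schubert curve along which $L_m$ moves. This curve is a conic for odd $n$, and a ruling of a quadric surface for even $n$. The bundle has degree zero on the other Schubert curves of $Fl$. So it corresponds to a fundamental weight of level one.

The principal character of the corresponding module is [K, Ch. 14]
$$\chi(\zeta)=\prod_{j>0\text{ odd},\ n\nmid j}(1-\zeta^j)^{-1}.$$
By (F2), for every Schubert variety $S$, the Hilbert series of $H^0(S,\mathcal P)$ is at most $\chi$ coefficientwise.

*Step 3: an infinitesimal family.* Put $f=\sum_{j\ge0}q_jz^{-j}$ with $q_0=1$. Let $\Omega$ be the $k$-algebra generated by the $q_j$, of degree $j$, subject to $f\bar f=1$. As $p\ne2$, we have $\Omega=k[q_1,q_3,q_5,\dots]$.

By [Mac, III.8], the functions $Q_\mu$, for strict partitions $\mu$, are a $\mathbb Z$-basis of the ring generated by Schur's $q_j$. They therefore give a $k$-basis of $\Omega$. Here $Q_\mu$ is the Pfaffian of $(Q_{(\mu_a,\mu_b)})_{a<b}$, with a zero part appended if necessary, and
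$$Q_{(b,a)}=q_bq_a+2\sum_{i=1}^a(-1)^iq_{b+i}q_{a-i}.$$

Let $\nu=1+\sum_{j>0}\nu_ju^{-j}$ be the determinant over $K$ of multiplication by $f$. Then $\deg\nu_j=j\ell$ and $\nu\bar\nu=1$. Put $\Omega'=\Omega$ for even $n$, and $\Omega'=\Omega/(\nu_1,\nu_3,\dots)$ for odd $n$. In the second case $\nu=1$ over $\Omega'$.

Fix $d$, and let $R=\Omega'/\Omega'_{>d}$. Let $g$ act by $f$ on $R((z))$ and, for even $n$, by $\nu^{-1}$ on $R((u))y$. Then $g\in LG(R)$. The point $g\lambda_m$ is a $\mathbb G_m$-equivariant morphism $\operatorname{Spec}R\to Fl_{\{m\}}$. By (F1), it factors through a Schubert variety $S$, which we choose to contain $X$. We take $N$ large in terms of $S$ and $d$.

*Step 4: its spinor coordinates.* For odd $n$, adjoin to the quadratic space an orthogonal vector $y$, fixed by $g$, with $\beta(y,y)=-1$. Replace $\lambda_m$ by $\lambda_m+k(1+y)$. This is the usual identification of an odd orthogonal Grassmannian with a component of an even one, and it preserves spinor coordinates.

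In both cases $g\lambda_m$ is now the graph of a skew map from $\lambda_m$ to the Lagrangian spanned by $1-y$ and the vectors of negative degree. The vectors $v_0=1+y$ and $v_a=z^a$ (for $a\ge1$) lift to this graph as
$$\eta_0=g(1+y),\qquad\eta_a=f\sum_{j<a}(-1)^jq_jz^{a-j}+\tfrac12(-1)^aq_a\eta_0.$$
To check this, use $f\bar f=1$: the first term of $\eta_a$ is $z^a-(-1)^aq_a$ plus terms of negative degree.

For $a,b\ge1$, the entries of the skew matrix are therefore
$$\beta(\eta_0,v_b)=(-1)^bq_b,$$
$$\beta(\eta_a,v_b)=(-1)^b\Big(\sum_{j<a}(-1)^jq_jq_{a+b-j}+\tfrac12(-1)^aq_aq_b\Big)=\tfrac12(-1)^{a+b}Q_{(b,a)}.$$
So its principal Pfaffians include a nonzero scalar multiple of every $Q_\mu$ with $|\mu|\le d$.

*Step 5: comparison.* Let $\Sigma\subset H^0(S,\mathcal P)$ be the space of spinor coordinates, and let $\sigma_0$ be the empty Pfaffian. By Step 4, the graded map $\sigma\mapsto(\sigma/\sigma_0)(g\lambda_m)$ sends $\Sigma$ onto $R$. Thus, for $j\le d$,
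$$\dim\Omega'_j\le\dim\Sigma_j\le\dim H^0(S,\mathcal P)_j\le[\zeta^j]\chi.\tag{3}$$
As $d$ is arbitrary, the Hilbert series of $\Omega'$ satisfies $H_{\Omega'}\le\chi$.

For even $n$, we have $H_{\Omega'}=\chi$ by definition. For odd $n$, put $\psi=\prod_{j\text{ odd}}(1-\zeta^{nj})^{-1}$. Graded Nakayama gives
$$\chi\psi=H_\Omega\le H_{\Omega'}\,\psi,$$
so again $H_{\Omega'}=\chi$.

Hence (3) consists of equalities. Choose $d$ at least as large as every degree occurring in $H^0(X,\mathcal P)$. The proposition follows, because $H^0(S,\mathcal P)\to H^0(X,\mathcal P)$ is surjective by Lemma 3.2(1). ∎

**Theorem 4.2.** *For $0\le i\le m$ and every Schubert variety $X\subset Fl_{\{i\}}$, the map $\bigwedge^{N+i}E^*\to H^0(X,\mathcal L_i)$ is surjective.*

*Proof.* Let $\kappa:\tilde X\to X$ be the preimage of $X$ in $Fl$. Put $\mathcal U=\mathcal U_i$ and $\mathcal T=\mathbb S^{\mathcal U}$. This is a vector bundle on $X$ of rank $2^{m-i}$.

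The fibres of $\kappa$ are products of the flag varieties of $Sp(L_i/L_{-i})$ and $SO(L_{n-i}/L_i)$. The pure spinor line of $L_m$ lies in $\kappa^*\mathcal T$, which gives a map $\mathcal T^*\to\kappa_*\mathcal P$. If $n$ is even and $i<m$, the other Lagrangian between $L_{m-1}$ and $L_{m+1}$ gives a second line bundle $\mathcal P'$ in the same way.

Apply Borel–Weil on the fibres. It holds in every characteristic for the spin and half-spin representations, since they are minuscule. We obtain
$$\mathcal T^*\cong\begin{cases}\kappa_*\mathcal P\oplus\kappa_*\mathcal P'&\text{if $n$ is even and } i<m,\\ \kappa_*\mathcal P&\text{otherwise.}\end{cases}$$

Sections of $\mathcal P$ on $\tilde X$ come from its image in $Fl_{\{m\}}$, by (F1). So they are spinor coordinates, by Proposition 4.1. Conjugating by $\tau$ gives the same for $\mathcal P'$, using the other half of $\mathbb S^*$. Hence $\mathbb S^*\to H^0(X,\mathcal T^*)$ is surjective.

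The dual $\mathbb S^*$ is also a simple Clifford module, with $E$ acting by transposes. So the same statements hold for
$$\mathcal T'=(\mathbb S^*)^{\mathcal U}=(\mathbb S/\mathcal U\mathbb S)^*.$$
By Lemma 3.2(3), the map
$$\operatorname{End}(\mathbb S)^*=(\mathbb S\otimes\mathbb S^*)^*\longrightarrow H^0\big(X,(\mathcal T\otimes\mathcal T')^*\big)\tag{4}$$
is surjective.

Since $p\neq2$, the exterior and Clifford algebras are canonically isomorphic as vector spaces. This gives a linear map $c:\bigwedge^{N+i}E\to\operatorname{End}(\mathbb S)$, which sends a wedge of pairwise orthogonal vectors to their Clifford product.

The product of a local basis of $\mathcal U$ induces an isomorphism $\mathbb S/\mathcal U\mathbb S\to\mathcal T$. Therefore
$$\mathcal T\otimes\mathcal T'=\mathcal Hom(\mathbb S/\mathcal U\mathbb S,\mathcal T)\cong\det\mathcal U\otimes\mathcal End(\mathcal T),$$
and $c$ embeds $\det\mathcal U$ as the scalars. The rank of $\mathcal T$ is a power of $2$, so the trace splits this embedding.

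It follows that $H^0(X,(\mathcal T\otimes\mathcal T')^*)\to H^0(X,\mathcal L_i)$ is surjective. Its composite with (4) factors through $c^*:\operatorname{End}(\mathbb S)^*\to\bigwedge^{N+i}E^*$, which proves the theorem. ∎

**Corollary 4.3.** *Let $A\subset Fl_{\{i\}}$ be a Schubert union, and let $\langle A\rangle$ be the span of its Plücker vectors. Then $\dim\langle A\rangle=h^0(A,\mathcal L_i)$. Every closed subscheme of finite type of $Fl_{\{i\}}$ that is contained in $\mathbb P\langle A\rangle$ is contained in $A$.*

*Proof.* By (F1), some Schubert variety $S$ contains both $A$ and the given subscheme. By Theorem 4.2, all sections of $\mathcal L_i$ on $S$ are linear forms. Now apply parts (1) and (2) of Lemma 3.2. ∎

## 5. Proof of Theorem A

Wedging with $\det(u\lambda_i/\lambda_{-N})$ embeds $\bigwedge^n\bar\Lambda_i$ linearly in $\bigwedge^{N+i}E$. So, for subschemes of (2), we may apply Corollary 4.3 to the Plücker vectors of $\mathcal F_i$. Put $A_i=M^{\rm loc}_{\{i\},k}$.

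*Step 1: $A_i$ is a Schubert union in one component of $\mathcal X_{\{i\}}$.* This is (F3), except when $n=2m$ and $i=m-1$. In that case, each component of $\mathcal X_{\{m-1,m\}}$ maps isomorphically to $\mathcal X_{\{m-1\}}$. So the proper morphism $M^{\rm loc}_{\{m-1,m\}}\to M^{\rm naive}_{\{m-1\}}$ is a closed immersion on both fibres, hence a closed immersion. Its image is $M^{\rm loc}_{\{m-1\}}$, and (F3) applies again.

*Step 2: $\langle A_i\rangle=\bar P_i$.* We have $\langle A_i\rangle\subset\bar P_i$, because $M^{\rm loc}\subset M^{\rm prim}$. Corollary 4.3 and semicontinuity give
$$\dim\langle A_i\rangle=h^0(A_i,\mathcal L_i)\ge h^0\big(M^{\rm loc}_{\{i\},F},\det\mathcal F_i^{-1}\big)\ge\dim P.$$
The last inequality holds because the generic fibre spans $P$. So equality holds.

*Step 3: $M^{\rm prim}_{\{i\},k}=A_i$.* This follows from Step 2 and Corollary 4.3, provided $M^{\rm prim}_{\{i\},k}$ lies in the component containing $A_i$. Only the case $n=2m$, $i=m$ needs an argument.

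In that case, periodicity shows that every $\mathcal F_j$ of a $k$-point of $M^{\rm prim}_{\{m\}}$ lies in $P\subset W^\epsilon\cap W^{r,s}$. Let $x_1,\dots,x_n$ be an $O_F$-basis of $\Lambda_j$. The vectors $x_l$ and $(\Pi-\pi)x_l$ form a basis of $\Lambda_j\otimes O$, and the latter span $V_-$. So the monomials occurring in an element of $W^{r,s}$ have at most $s$ factors $x_l$.

Reducing modulo $\pi$, we see that $\mathcal F_j\to\bar\Lambda_j/\Pi\bar\Lambda_j$ has rank at most $s$. This is the wedge condition. So the point lies in $M^{\rm spin}_{\{m\}}$, and hence in $A_m$ by (F4).

*Step 4: general $I$.* Let $\kappa_i:\mathcal X_I\to\mathcal X_{\{i\}}$ be the projections. By (2) and Step 3,
$$M^{\rm prim}_{I,k}=\bigcap_{i\in I}\kappa_i^{-1}(A_i)$$
as schemes. The $\kappa_i$ are smooth and proper, so each $\kappa_i^{-1}(A_i)$ meets each component in a Schubert union. By Lemma 3.2(1), the intersection is reduced.

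The $k$-points of the intersection satisfy the wedge and spin conditions, since these hold on every $M^{\rm loc}_{\{i\}}$. By (F4), they lie in $M^{\rm loc}_{I,k}$. Hence $M_{I,k}^{\rm prim}=M^{\rm loc}_{I,k}$, and therefore $M_I^{\rm prim}=M_I^{\rm loc}$. ∎

## 6. Proof of Theorem B

Choose an orthonormal $O_F$-basis $x_1,\dots,x_n$ of $\Lambda_0$, and put $y_l=\Pi x_l$. Then the $x_l,y_l$ form a symplectic basis of $\bar\Lambda_0$. Write
$$\mathbb M=\textstyle\bigwedge^\bullet\bar\Lambda_0=\bigotimes_{l=1}^n\big(\operatorname{span}(x_l,y_l)\oplus\operatorname{span}(1,x_l\wedge y_l)\big).$$

Let $SL_2\times SL_2$ act on each tensor factor as follows. The first $SL_2$ acts by its standard representation on the first summand, and the second $SL_2$ on the second summand. The highest weight vectors are $y_l$ and $x_l\wedge y_l$.

A monomial with $c$ factors $x$ and $d$ factors $y$ has weight $(d-c,\ c+d-n)$. The maximal unipotent subgroup $H\cong\mathbb G_a^2$ acts through the operators $\bigwedge^\bullet(1+a\Pi)$ and multiplication by $\prod_l(1+b\,x_l\wedge y_l)$.

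Let $\mathcal F_0$ be an $R$-point of $M^\wedge_{\{0\},k}$, and let $w$ be a local generator of $\bigwedge^n\mathcal F_0$. It has three properties.

* The operator $\bigwedge^\bullet(1+a\Pi)$ multiplies $w$ by $\det(1+a\Pi\mid\mathcal F_0)$. This equals $1$ in $R[a]$, by the Kottwitz condition.
* Multiplication by $\prod_l(1+b\,x_l\wedge y_l)$ fixes $w$, because $\mathcal F_0$ is Lagrangian. The Lagrangian Grassmannian is flat over $\mathbb Z$, so it suffices to check this in characteristic zero. There the product is $\exp(b\omega)$ with $\omega=\sum x_l\wedge y_l$, and $\omega\wedge w=0$.
* Every monomial of $w$ has at most $s$ factors $x$. For $r\ne s$, the wedge condition says that the $(s+1)$-minors of $\mathcal F_0\to(\bar\Lambda_0/\Pi\bar\Lambda_0)\otimes R$ vanish, and Laplace expansion gives the claim. For $r=s$, the claim holds because $H$-invariant vectors have dominant weights.

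Thus $w\in C\otimes R$, where
$$C=\bigoplus_{c\le s}(\mathbb M^H)_{(n-2c,\,0)}.$$

The module $\mathbb M$ is a direct sum of tensor products of standard representations. So it has a good filtration, and $\dim(\mathbb M^H)_\lambda$ is the multiplicity of the Weyl character of $\lambda$ in the character of $\mathbb M$ [J, II.4]. Consequently
$$\dim C=\dim\mathbb M_{(r-s,0)}-\dim\mathbb M_{(r-s,2)}=\binom ns\binom nr-\binom n{s+1}\binom n{r+1}.$$
By (1), this is $\dim P$.

Since $A_0\subset M^\wedge_{\{0\},k}$, Step 2 of §5 gives $\bar P_0=\langle A_0\rangle\subset C$. Hence $C=\bar P_0$, and
$$M^\wedge_{\{0\},k}\subset M^{\rm prim}_{\{0\},k}=M^{\rm loc}_{\{0\},k}.$$
So $M^\wedge_{\{0\}}$ is flat.

Consider the open chart of the special fibre on which $\mathcal F_0$ has a basis $y_l+\sum_{l'}X_{l'l}x_{l'}$. It is the matrix scheme of Theorem B, except that the minors are omitted when $r=s$. It is reduced by (F3). When $r=s$, the minors vanish on this reduced scheme because $X^2=0$. ∎

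## 7. Proof of Theorem C

The hypotheses give $m\ge s+2\ge4$. We construct a point of $M_I^{\rm ss}$ over $k[a,b]/(a^2,b^2)$ which does not lie in $M_I^{\rm loc}$.

### 7.1. A two-parameter family

Let $D=\{5,\dots,s+2\}$, a set of $s-2$ indices, and let $D^*=\{l^*:l\in D\}$. Put
$$(1',2',3',4')=(2^*,1^*,4^*,3^*),\qquad(c_1,c_2,c_3,c_4)=(a,-a,b,-b).$$
Define a unitary transformation $g$ over $k[a,b]$ by
$$e_l\mapsto e_l+c_le_{l'}\quad(l\le4),\qquad e_l\mapsto u^{-1}e_l,\quad e_{l^*}\mapsto-ue_{l^*}\quad(l\in D),$$
fixing the other basis vectors. Its determinant is $\pm1$. By (2), the chain $g\lambda_\bullet$ defines a morphism $\gamma:\mathbb A^2_k\to M^{\rm naive}_{I,k}$.

Fix $j$. Write the standard basis of $\Lambda_j$ as $x_l=\Pi^{-n_l}e_l$, and put $y_l=\Pi x_l$. The integers $n_l$ are nonincreasing and differ by at most one. So $\delta_l=n_l-n_{l'}$ lies in $\{0,1\}$ for $l\le4$.

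On $\gamma$, the module $\mathcal F_j$ has the following basis:

- $f_l=y_l+\delta_lc_lx_{l'}$ for $l\le4$;
- $x_l$ and $y_l$ for $l\in D$;
- $y_l$ for $l>4$ with $l\notin D\cup D^*$.

Let $\sum a^\alpha b^{\alpha'}w_{\alpha\alpha'}$ be the wedge product of this basis.

In this basis, the matrix of $\Pi$ has $s-2$ entries $1$ and four entries $\delta_lc_l$, in distinct rows and columns. Its other entries vanish. So its $(s+1)$-minors lie in $(a^2b,ab^2)$. Hence the wedge condition holds on both coordinate axes and on
$$Z=\operatorname{Spec}k[a,b]/(a^2,b^2).$$

### 7.2. The strengthened spin condition holds on $Z$

Let $e_l^\pm$ be the components of $e_l$ in $V_\pm$, so that $(e_l^+,e^-_{l^*})=\frac12$. Put
$$\tilde y_l=(\Pi-\pi)x_l=2(-\pi)^{1-n_l}e_l^-.$$
The vector
$$w=\bigwedge_{l\in D}(x_l\wedge y_l)\wedge\bigwedge_{l\notin D\cup D^*}\tilde y_l$$
is the Plücker vector of a point of the generic fibre for signature $(r+2,s-2)$. So $w\in W^\epsilon\cap W^{r+2,s-2}$.

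Define $\xi$ over $F[a,b]$ by $\xi e_l^-=c_le^+_{l'}$ for $l\le4$, with $\xi$ zero on the other vectors $e_l^\pm$. It is skew for $(\,,)$ and has square zero, so $1+\xi\in SO(V)$. It maps $V_-$ to $V_+$ and kills $V_+$. Hence all coefficients of $\bigwedge^n(1+\xi)\,w$ lie in $W^\epsilon$, and the coefficient of $ab$ lies in $U:=W^\epsilon\cap W^{r,s}$.

The vector $\tilde y_{l'}$ is a factor of $w$, and modulo this vector
$$\xi\tilde y_l\equiv2(-1)^{1-n_l}\pi^{1-\delta_l}c_lx_{l'}.$$
If $\delta_1=\delta_2=1$, then $n_1=n_2$; the same holds for the indices $3,4$. Therefore $\bigwedge^n(1+\xi)\,w$ is integral, and its reduction is
$$\pm\sum(\pm2a)^\alpha(\pm2b)^{\alpha'}w_{\alpha\alpha'}.$$
It follows that $\gamma$ satisfies the spin condition and that $w_{11}\in\bar U_j$.

The two coordinate axes now map to $M_I^{\rm spin}$. They are reduced, so by (F4) they map to $M_I^{\rm loc}\subset M_I^{\rm ss}$. Hence $w_{00},w_{10},w_{01}\in\bar U_j$ as well. This holds for every $j$, so $\gamma|_Z$ is a point of $M_I^{\rm ss}$.

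### 7.3. The point is not in $M_I^{\rm loc}$

Choose $i\in I$ with $i\ge4$. Since $\Lambda_i\subset\Lambda_{n-i}$, the form $(\,,)$ is defined on $\bar\Lambda_i$. The span of the $y_l$ is isotropic. So is $\mathcal F_i$, because it maps into its annihilator $\mathcal F_{n-i}$.

Write $v=v_x+v_y$ for the decomposition along the $x_l$ and the $y_l$. Define an alternating form on $\mathcal F_i$ by
$$\theta(v,v')=(v_x,v'_y)-(v'_x,v_y).$$
If $v_x=0$, then $\theta(v,v')=-(v',v)=0$ for all $v'\in\mathcal F_i$.

Consider the open subset of $M^\wedge_{I,k}$ on which the coefficients of the $x_l$, $l\in D$, give a surjection $\mathcal F_i\to\mathcal O^{s-2}$. It contains $\gamma(Z)$. Let $\mathcal F'$ be the kernel of this surjection.

At a $k$-point, the map $v\mapsto v_x$ has rank at most $s$ on $\mathcal F_i$. So it has rank at most $2$ on $\mathcal F'$, and $\theta|_{\mathcal F'}$ has rank at most $2$. Since $M^{\rm loc}_{I,k}$ is reduced, all $4\times4$ Pfaffians of $\theta|_{\mathcal F'}$ vanish on its intersection with this open subset.

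For $j=i$, all four $\delta_l$ equal $1$, and $(x_{l^*},y_l)=1$ for $l\le4$. The vectors $f_1,\dots,f_4$ lie in $\mathcal F'$, and
$$\theta(f_1,f_2)=2a,\qquad\theta(f_3,f_4)=2b.$$
The pairings between $\{f_1,f_2\}$ and $\{f_3,f_4\}$ vanish. So the Pfaffian is $4ab$, which is nonzero on $Z$.

Thus $\gamma|_Z$ is not a point of $M_I^{\rm loc}$. Hence $M_I^{\rm loc}\subsetneq M_I^{\rm ss}\subset M_I^{\rm spin}$, and neither of the two larger schemes is flat. ∎
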